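\documentclass[11pt]{article}
\usepackage{latexsym,amssymb,amsmath}
\usepackage[margin=28mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{{\bf R}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\ve}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}
\title{Inverse square potentials and quantization of\\ type II blow-up rates without radial symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $U_*$ be the singular steady state of $\partial_tu=\Delta u+u^p$ on $\R^N$, where $N\ge 11$ and $p$ is larger than the Joseph--Lundgren exponent. The linearization at $U_*$ is a nonnegative Schr\"odinger operator with an inverse square potential. We use the structure of its heat equation to classify blow-up modeled on $U_*$, with no symmetry assumption, for all but finitely many $p$. If one sequence of rescalings of $u$ converges to $U_*$, then either $u$ is a single concentrating steady state and blows up at one of the Herrero--Vel\'azquez rates, or $u$ blows up faster than every power.
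\end{abstract}

\section{Introduction}
Heat semigroups $e^{-tH}$ of nonnegative Schr\"odinger operators with inverse square potentials are the subject of a large literature; see e.g. \cite{S}, \cite{DS}, \cite{VZ} and \cite{IKO}. For radial potentials, Ishige and Tateishi \cite{IT1}, \cite{IT2} determined the decay of $e^{-tH}$ and its derivatives in Lorentz spaces. Their analysis shows that, inside a parabolic cone, a solution splits into modes which behave like the harmonic functions $h_k$ of $H$. The leading mode is a time-dependent multiple of the positive harmonic function $h_0$.

An important source of such operators is the semilinear heat equation
\begin{equation}
\tag{P}
\partial_tu=\Delta u+u^p,\quad u>0\qquad\mbox{in}\quad\R^N\times(0,T).
\end{equation}
Solutions are understood to be classical and bounded on $\R^N\times(0,T')$ for every $T'<T$. Set $m:=2/(p-1)$. Blow-up at time $T$ is of type~I if $(T-t)^{m/2}\|u(t)\|_{L^\infty}$ stays bounded, and of type~II otherwise. We assume throughout that
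$$
N\ge 11,\qquad p>p_{JL}:=1+\frac{4}{N-4-2\sqrt{N-1}}.
$$
Then (P) has the singular steady state $U_*(x):=L|x|^{-m}$, where $L^{p-1}=m(N-2-m)$. The linearization at $U_*$ is the subcritical operator
$$
H:=-\Delta-\Lambda|x|^{-2},\qquad \Lambda:=(m+2)(N-2-m)<\frac{(N-2)^2}{4}.
$$
Herrero and Vel\'azquez \cite{HV} (see also \cite{Mi1}) used $H$ to construct radial type~II solutions with a discrete set of blow-up rates. Radial type~II solutions converge to $U_*$ in self-similar variables \cite{MM}. Under some additional hypotheses, Matano \cite{Ma} and Mizoguchi \cite{Mi2}, \cite{Mi3} proved that they have no other rates. These proofs count intersections of radial solutions. Collot \cite{C} constructed nonradial solutions with the same rates, but as far as we know no classification of these rates was available without radial symmetry.

The aim of this paper is such a classification. We consider solutions satisfying the following condition at a point $a\in\R^N$:
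\begin{equation}
\tag{S}
\left\{
\begin{array}{l}
\mbox{there exists a sequence $\rho_n\to+0$ such that}\\[3pt]
\rho_n^mu(a+\rho_nx,T+\rho_n^2t)\to U_*(x)\quad\mbox{in}\quad L^{p+1}_{\rm loc}(\R^N\times(-\infty,0)).
\end{array}
\right.
\end{equation}

Some notation is needed for the statement. Let $\omega_k:=k(N+k-2)$ for $k\in\{0,1,2,\dots\}$, and let $\gamma_k$ be the smaller root of $s(N-2-s)=\Lambda-\omega_k$. If $Y_k$ is a spherical harmonic of degree $k$, then $|x|^{-\gamma_k}Y_k(x/|x|)$ is harmonic for $H$. Set
$$
\gamma:=\gamma_0,\qquad h(x):=|x|^{-\gamma},\qquad\kappa:=\gamma-m.
$$
We assume the nonresonance condition
\begin{equation}
\tag{N}
\mbox{$\kappa$ is not an even integer.}
\end{equation}
Since $\kappa(N-2-2m-\kappa)=2(N-2-m)$ and $2<\kappa<N/2$, condition (N) fails for only finitely many $p$ in each dimension. Let $\Phi$ be the radial solution of $\Delta\Phi+\Phi^p=0$ in $\R^N$ with $\Phi(0)=1$, and set $\Phi_\ve(x):=\ve^{-m}\Phi(x/\ve)$.

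Our main result is the following.
\begin{theorem}
\label{T}
Assume {\rm (N)}. Let $u$ be a solution to {\rm (P)} which satisfies {\rm (S)} at $a$. Then the convergence in {\rm (S)} holds along every sequence $\rho_n\to+0$, the point $a$ is an isolated blow-up point, and $u(x,T)/U_*(x-a)\to1$ as $x\to a$. Furthermore, exactly one of the following holds.
\begin{itemize}
\item[{\rm (a)}] There exist an integer $\ell>\kappa/2$, a constant $c>0$ and an $\R^N$-valued polynomial $\xi$ with $\xi(T)=a$ such that
$$
\lim_{(x,t)\to(a,T)}\frac{u(x,t)}{\Phi_{\ve(t)}(x-\xi(t))}=1,\qquad\mbox{where}\quad\ve(t):=c\,(T-t)^{\ell/\kappa}.
$$
\item[{\rm (b)}] $(T-t)^K\|u(t)\|_{L^\infty(B(a,r))}\to\infty$ as $t\to T$, for all $K>0$ and $r>0$.
\end{itemize}
\end{theorem}
In particular, the only polynomial rates are those of Herrero and Vel\'azquez.
\begin{corollary}
\label{Co}
In the setting of Theorem~{\rm\ref{T}}, assume that
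$\liminf_{t\to T}(T-t)^K\|u(t)\|_{L^\infty(B(a,r))}<\infty$ for some $K$, $r>0$. Then there exists an integer $\ell>\kappa/2$ such that, for all small $r>0$,
$$
\lim_{t\to T}\,(T-t)^{\ell m/\kappa}\|u(t)\|_{L^\infty(B(a,r))}\quad\mbox{exists in}\quad(0,\infty).
$$
Moreover, the maximum points of $u(\cdot,t)$ in $B(a,r)$ lie within $o((T-t)^{\ell/\kappa})$ of a polynomial curve $\xi(t)$.
\end{corollary}
\begin{remark}
{\rm (i)} Condition {\rm (S)} holds if $(T-t)^{m/2}u(a+\sqrt{T-t}\,y,t)\to U_*(y)$ locally uniformly for $y\ne0$; see \eqref{morrey}. Some condition of this kind is needed, because nonradial type~II blow-up can also be modeled on lower dimensional steady states {\rm\cite{CMR}, \cite{DMW}}. We assume no symmetry, no monotonicity and no pointwise upper bound near $a$.
\newline
{\rm (ii)} We know no example of {\rm (b)} and expect that it does not occur, but we do not prove this.
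\newline
{\rm (iii)} We treat neither $p=p_{JL}$ nor the exponents excluded by {\rm (N)}. Logarithmic corrections appear at some of the latter {\rm\cite{Se}}.
\end{remark}

As in \cite{IT1}, we divide by the positive harmonic function $h$ and follow the value of the quotient at the pole. This value determines the height of $u$. There are two difficulties. First, the nonradial modes may be much larger than the radial one, and they have to be removed to all orders. We absorb them into approximate solutions with a moving singularity, of the kind studied in \cite{SY}. Second, (S) gives no pointwise control at the smallest scale, where the limit could be a singular and nonradial solution. Thus the symmetry theorems for smooth steady states \cite{Z}, \cite{G} and the Liouville theorem of \cite{PY} do not apply. We apply Brock's continuous Steiner symmetrization \cite{B} to $u(\cdot,t)$ before passing to the limit, and control the error by $\|\partial_tu\|_{L^2}$. The combination of a linear approximation with a rigidity theorem at the smallest scale is modeled on the work of Edelen and Spolaor \cite{ES} on minimal surfaces near quadratic cones.

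Section~2 collects facts on $H$ and on the Giga--Kohn energy. Section~3 identifies the limits at the smallest scale. Section~4 expands $u$ around an approximate singular solution. In Section~5 we construct these approximate solutions and prove Theorem~\ref{T} and Corollary~\ref{Co}.

\section{Preliminaries}
After a translation and a scaling, we assume from now on that $a=0$, that $u$ is defined for $-4<t<0$, and that the blow-up time is $0$. We write $\R^N_*:=\R^N\setminus\{0\}$, $B_r:=B(0,r)$ and
\begin{gather*}
u_\rho(x,t):=\rho^mu(\rho x,\rho^2t),\qquad \sigma(x,t):=\max\{|x|,\sqrt{|t|}\},\\
Q_\rho:=\{(x,t):x\ne0,\ t<0,\ \sigma(x,t)\le\rho\}.
\end{gather*}
The constants $C$ and $c$ are positive and may change at each occurrence.

\subsection{The operator $H$ and steady states}
The function $g(s):=s(N-2-s)$ is increasing for $s\le(N-2)/2$, and $m+2<(N-2)/2$. Since $\Lambda-g(m+2)>0$, $\Lambda-g(m+1)=\omega_1$ and $\Lambda-g(m)<\omega_2$, we have
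\begin{equation}
\label{roots}
\gamma>m+2,\qquad\gamma_1=m+1,\qquad\gamma_k<m\quad\mbox{for}\quad k\ge2.
\end{equation}
Set $d:=N-2\gamma>2$ and $\gamma_*:=N-2-\gamma>\gamma$. Then $H|x|^{-\gamma_*}=0$ in $\R^N_*$. It is known (see \cite{JL}, \cite{GNW}) that $\Phi_\ve$ is strictly decreasing in $|x|$ and in $\ve$, and that
\begin{equation}
\label{Phi}
0<\Phi_\ve<U_*,\qquad U_*-\Phi_\ve=(b\ve^\kappa+o(1))h\quad\mbox{as}\quad|x|\to\infty,
\end{equation}
for some $b>0$. Every positive radial steady state in $\R^N_*$ is either $U_*$ or some $\Phi_\ve$; see \cite{SZ}.

Let $v\ge0$ be a Lipschitz subsolution of $\partial_tv+Hv=0$ in $\Omega\times(t_1,t_2)$ which vanishes on $\partial\Omega$, where $\Omega\subset B_R$. The Hardy inequality and $\Lambda<(N-2)^2/4$ give
\begin{equation}
\label{decay}
\|v(t_2)\|_{L^2(\Omega)}\le e^{-c(t_2-t_1)/R^2}\|v(t_1)\|_{L^2(\Omega)}.
\end{equation}

Define $\cL\zeta:=-h^{-1}H(h\zeta)=h^{-2}\,{\rm div}(h^2\nabla\zeta)$. On radial functions $\cL$ acts as the Laplacian in dimension $d$. For $j$, $k\in\{0,1,2,\dots\}$ and each $Y_k$, the equation $\partial_tP=\cL P$ has a unique solution of the form
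\begin{equation}
\label{poly}
P(x,t)=Y_k\Big(\frac{x}{|x|}\Big)\sum_{i=0}^jc_i\,t^{j-i}|x|^{\gamma-\gamma_k+2i},\qquad c_0=1.
\end{equation}
It is parabolically homogeneous of degree $\gamma-\gamma_k+2j$. Let $\cD$ be the set of these degrees, and let $\cP_\mu$ be the span of the solutions of degree $\mu$. The set $\cD$ is locally finite, and $\kappa\notin\cD$ by (N) and \eqref{roots}. At $t=-1$ the functions \eqref{poly} are Laguerre functions. They are complete for the inner product
$$
\langle P_1,P_2\rangle:=\int_{\R^N}P_1(x,-1)P_2(x,-1)e^{-|x|^2/4}h^2\,dx,
$$
and the spaces $\cP_\mu$ are mutually orthogonal. For $P\in\cP_\mu$ and $t<0$, set $P^*:=|t|^{-\mu-d/2}e^{-|x|^2/(4|t|)}P$. Euler's identity gives
\begin{equation}
\label{adj}
\partial_tP^*+\cL P^*=0,\qquad|P^*|+|x||\nabla P^*|\le C|t|^{-\frac{\mu+d}{2}}e^{-\frac{|x|^2}{8|t|}}.
\end{equation}
\begin{lemma}
\label{Llin}
Let $0\le\mu_1\le\mu_2$. If $\partial_t\zeta=\cL\zeta$ and $|\zeta|\le C(\sigma^{\mu_1}+\sigma^{\mu_2})$ in $\R^N_*\times(-\infty,0)$, then $\zeta\in\sum_{\mu_1\le\mu\le\mu_2}\cP_\mu$.
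\end{lemma}
{\bf Proof.}
For $P\in\cP_\mu$, the integral $\int\zeta P^*h^2\,dx$ does not depend on $t$. Indeed, a cutoff at $|x|=\lambda$ produces an error $O(\lambda^{d-2})$. The integral is bounded by $C|t|^{(\mu_1-\mu)/2}+C|t|^{(\mu_2-\mu)/2}$, so it vanishes unless $\mu\in[\mu_1,\mu_2]$. The lemma follows from completeness.
$\Box$

\subsection{Energy and compactness}
Let $\Gamma(y):=(4\pi)^{-N/2}e^{-|y|^2/4}$. For $x_0\in\R^N$, $s\in[-1,0]$ and $0<\tau\le s+3$, set $w(y,\tau):=\tau^{m/2}u(x_0+\sqrt\tau y,s-\tau)$ and
$$
I:=\int w^2\Gamma\,dy,\qquad J:=\int w^{p+1}\Gamma\,dy,\qquad
E:=\int\Big(\frac12|\nabla w|^2+\frac m4w^2\Big)\Gamma\,dy-\frac{J}{p+1}.
$$
These are functions of $(x_0,s;\tau)$. By Giga and Kohn \cite{GK},
\begin{equation}
\label{GK}
\tau\partial_\tau E=\int|\tau\partial_\tau w|^2\Gamma\,dy,\qquad
\frac\tau2\partial_\tau I=2E-\frac{p-1}{p+1}J,\qquad I^{\frac{p+1}{2}}\le\min\{J,CE\}.
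\end{equation}
(If $I^{(p+1)/2}\le CE$ failed, the other relations would force $I$ to blow up at some $\tau>0$.) For $\varphi\in C_c^\infty((0,s+3))$ it follows that
\begin{equation}
\label{GK2}
\frac{p-1}{p+1}\int\varphi J\,\frac{d\tau}{\tau}=2\int\varphi E\,\frac{d\tau}{\tau}+\frac12\int\varphi'I\,d\tau.
\end{equation}
Since $u$ and $\nabla u$ are bounded at $t=-3$, the functions $E$ and $I$ are uniformly bounded. Then \eqref{GK2} yields
\begin{equation}
\label{morrey}
\int_{s-4r^2}^{s-r^2}\int_{B(x_0,r)}(|\nabla u|^2+u^{p+1})\,dx\,dt\le Cr^{N-2m}
\end{equation}
for $x_0\in\R^N$, $s\in[-1,0]$ and $0<r\le1/2$.

We call
$$
u_n(x,t):=r_n^mu(x_n+r_nx,t_n+r_n^2t)
$$
an \emph{inner sequence} if $(x_n,t_n)\to(0,0)$, $t_n<0$ and $r_n^2/|t_n|\to0$. We call $u_n:=u_{r_n}$ with $r_n\to0$ an \emph{outer sequence}. The limiting time intervals are $\R$ and $(-\infty,0)$, respectively. Estimate \eqref{morrey} is scale invariant. By the Aubin--Lions lemma, every such sequence has a subsequence converging in $L^q_{\rm loc}$, for all $q<p+1$, to a distributional solution.

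The next lemma is a form of the known $\epsilon$-regularity theorem \cite{CDZ}. We include a proof.
\begin{lemma}
\label{Leps}
There exist $\epsilon_0$, $\theta>0$ with the following property. Let $-1/2<t<0$, $0<r\le1/2$ and
$\int_{t-r^2}^t\int_{B(x,r)}u^{p+1}\le\epsilon_0r^{N-2m}$.
Then $u(y,s)\le Cr^{-m}$ whenever $|y-x|\le\theta r$, $|s-t|\le\theta^2r^2$ and $s<0$.
\end{lemma}
{\bf Proof.}
Let $\theta\le1/5$ and $\tau_0:=4\theta^2r^2$. Consider centers $(x_0,s_0)$ with $|x_0-x|\le2\theta r$, $|s_0-t|\le2\theta^2r^2$ and $s_0<0$. Using the hypothesis in $B(x,r)$, and \eqref{morrey} on balls of radius $\sqrt{\tau_0}$ outside it, we get
$$
\int_{\tau_0}^{4\tau_0}J\,\frac{d\tau}{\tau}\le C_\theta\epsilon_0+Ce^{-c/\theta^2}.
$$
Choose $\theta$ small and then $\epsilon_0$ small. By \eqref{GK} and \eqref{GK2}, $E(x_0,s_0;\tau_0)$ is as small as we wish, and hence so is $I(x_0,s_0;\tau)$ for all $\tau\le\tau_0$.

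Set $D(x_0,s_0):=\theta r-\max\{|x_0-y|,\sqrt{s-s_0}\}$ for $s_0\le s$, and maximize $uD^m$ over $\{D\ge0\}$. Suppose that the maximum exceeds $2^m$. At a maximum point $(x_0,s_0)$ set $\lambda:=u(x_0,s_0)^{-1/m}<D/2$. Then $u\le2^m\lambda^{-m}$ in the backward cylinder of radius $\lambda$ at $(x_0,s_0)$. By parabolic regularity, $u\ge\lambda^{-m}/2$ in the backward cylinder of radius $c\lambda$. Thus $I(x_0,s_0;c^2\lambda^2)$ is bounded below by a constant depending only on $N$ and $p$, a contradiction. Hence $u(y,s)\le(2/\theta r)^m$.
$\Box$\vspace{5pt}

Consequently, if an inner or outer sequence converges in $L^{p+1}_{\rm loc}$, then it converges uniformly near every point at which the limit is locally bounded.
\begin{lemma}
\label{Lstrong}
Assume {\rm (S)}. Let $\{u_n\}$ be an inner or outer sequence with $u_n\to U_*$ in $L^1_{\rm loc}$. Then $u_n\to U_*$ in $L^{p+1}_{\rm loc}$. In the inner case the convergence is locally uniform in $\R^N_*\times\R$. In the outer case it is uniform on $Q_K\cap\{|x|\ge1/K\}$ for every $K$.
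\end{lemma}
{\bf Proof.}
Set $J_*:=\int U_*^{p+1}\Gamma\,dy$ and $2E_*:=\frac{p-1}{p+1}J_*$. The tails of all the Gaussian integrals below are controlled by \eqref{morrey}. By (S), \eqref{GK2} and the monotonicity of $E$, we have $E(0,0;\tau)\to E_*$ as $\tau\to0$. Since $E$ is continuous in $(x_0,s)$ and nondecreasing in $\tau$, it follows that $\limsup E(x_0,s;\tau)\le E_*$ as $(x_0,s,\tau)\to0$.

Apply \eqref{GK2} to $u_n$ with $\varphi\ge0$ and center $(0,s)$, where $s=0$ in the outer case. The last term tends to $0$, because $u_n\to U_*$ in $L^2_{\rm loc}$. Hence $\limsup\int\varphi J\,d\tau/\tau\le J_*\int\varphi\,d\tau/\tau$. Together with weak convergence, this gives strong convergence in $L^{p+1}_{\rm loc}$. The remaining assertions follow from Lemma~\ref{Leps} and equicontinuity. To reach $t=0$ in the outer case, apply Lemma~\ref{Leps} with a small $r$ and $t=-\theta^2r^2$.
$\Box$

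\section{Limits at the smallest scale}
In this section we show that the limit of an inner sequence is determined by its coefficient of $h$ at spatial infinity.
\begin{proposition}
\label{Pcore}
Assume {\rm (S)}. Let $\{u_n\}$ be an inner sequence and $A\in\R$. Assume that there is a function $\omega$ with $\omega(R)\to0$ as $R\to\infty$ such that
\begin{equation}
\label{hyp}
\limsup_{n\to\infty}\ \sup_{\mathcal K}\Big|\frac{u_n-U_*}{h}+A\Big|\le\omega(R)
\end{equation}
for all large $R$ and all compact sets ${\mathcal K}\subset\{|x|\ge R\}\times\R$. Then $A\ge0$. If $A=0$, then $u_n\to U_*$ locally uniformly in $\R^N_*\times\R$. If $A=b\ve^\kappa>0$, then $u_n\to\Phi_\ve$ locally uniformly in $\R^N\times\R$.
\end{proposition}
The proof uses the following symmetry lemma. It requires no uniform upper bound on the functions near the origin.
\begin{lemma}
\label{Lsym}
Let $w_j\in C^2(\R^N)$ be positive, and set $g_j:=-\Delta w_j-w_j^p$. Assume that $w_j\to S$ in $C^2_{\rm loc}(\{|x|>R_1\})$, where
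\begin{equation}
\label{Sdecay}
|\nabla^i(S-\Phi)(x)|\le C|x|^{-\gamma_*-i}\quad\mbox{for}\quad|x|>R_1,\ i\in\{0,1,2\}.
\end{equation}
Assume also that, for every $R>R_1$,
\begin{equation}
\label{gj}
\|g_j\|_{L^2(B_R)}\big(1+\|\nabla w_j\|_{L^2(B_R)}\big)\to0,\qquad
\liminf_{j\to\infty}\,\inf_{B_R}w_j\ge\Phi(R)-CR^{-\gamma_*}.
\end{equation}
Then $S$ is radially symmetric about some point $x_0$ in some annulus centered at $x_0$.
\end{lemma}
{\bf Proof.}
We recall the continuous Steiner symmetrization $W^\tau$, $\tau\ge0$, in the $x_1$-direction \cite{B}. Let $W\ge0$ be Lipschitz and supported in $\overline{B_\rho}$, and write $D(W):=\int|\nabla W|^2dx$. The set $\{W^\tau>c\}$ is obtained from $\{W>c\}$ by a rearrangement on each line parallel to the $x_1$-axis. If the section is one interval, its length is kept and its midpoint is multiplied by $e^{-\tau}$. The function $W^\tau$ is Lipschitz, supported in $\overline{B_\rho}$ and equimeasurable with $W$. The operation commutes with composition by continuous nondecreasing functions vanishing at $0$, and
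\begin{equation}
\label{brock}
D(W^\tau)\le D(W),\qquad\|W^\tau-W\|_{L^2}\le\rho\tau\|\nabla W\|_{L^2}.
\end{equation}

Fix a large $R$, and let $R'\ge100R$. Let $\chi$ be a standard cutoff function, equal to $1$ in $B_{R'}$ and supported in $B_{2R'}$. For large $j$ set
$$
\tilde w:=\Phi+\chi(w_j-\Phi),\qquad W:=(\tilde w-\Phi(4R'))_+.
$$
For $|x|\ge R/2$ the function $\tilde w$ satisfies \eqref{Sdecay} with a constant independent of $R'$. By this and \eqref{gj}, for $0<c\le\Phi(R)$ the set $\{\tilde w>c\}$ is, after scaling, a $C^2$-small perturbation of a ball. In particular it is strictly convex, and $W$ is supported in $\overline{B_{4R'}}$. Write $x=(x_1,x')$, and write the sections of $\{\tilde w>c\}$ as $(q-l,q+l)$. Then $l$ and $q$ are $C^1$ functions of $(x',c)$ on a connected open set, and $\partial_c(l\pm q)<0$.
\vspace{3pt}\newline
\underline{Step 1}: We bound $D(W^\tau)-D(W)$ from below. We have
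$$
-\Delta\tilde w=\tilde w^p+g_j{\bf 1}_{B_{R'}}+e,
$$
where $e$ is supported in $\Omega:=\{R'\le|x|\le2R'\}$ and $|e|\le CR'^{-\gamma_*-2}$. Let $x^\pm$ be the endpoints of a section at a level $c\in[\Phi(3R'),\Phi(R'/2)]$. Since $\big||x^+|^2-|x^-|^2\big|=4l|q|$ and $\tilde w(x^+)=\tilde w(x^-)$,
$$
C^{-1}R'^{-m-2}\,l|q|\le|\Phi(x^+)-\Phi(x^-)|=|(\tilde w-\Phi)(x^+)-(\tilde w-\Phi)(x^-)|\le ClR'^{-\gamma_*-1}.
$$
Thus these sections move by at most $C\tau R'^{m+1-\gamma_*}$. Since $|\nabla\tilde w|\le CR'^{-m-1}$ near $\Omega$, we get $|W^\tau-W|\le C\tau R'^{-\gamma_*}$ in $\Omega$ for small $\tau$. Next, equimeasurability, Taylor's formula and \eqref{brock} give $\int\tilde w^p(W^\tau-W)\,dx=O(\tau^2)$ for fixed $j$ and $R'$. As $W^\tau-W\in H^1_0(B_{4R'})$ and $N-2-2\gamma_*=2-d$, we obtain
\begin{equation}
\label{lower}
\begin{split}
D(W^\tau)-D(W)&\ge2\int\nabla W\cdot\nabla(W^\tau-W)\,dx\\
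&\ge-O(\tau^2)-8R'\tau\|g_j\|_{L^2(B_{R'})}\|\nabla W\|_{L^2}-C\tau R'^{2-d}.
\end{split}
\end{equation}
\underline{Step 2}: We bound the same quantity from above. Let $W_1:=(\min\{\tilde w,\Phi(R)\}-\Phi(2R))_+$. Apply \eqref{brock} to the layers of $W$ above and below $W_1$. This gives $D(W^\tau)-D(W)\le D(W_1^\tau)-D(W_1)$. Set
$$
\Psi(v,s):=\frac{1+|v|^2}{|s|}\quad(v\in\R^{N-1},\ s<0),\qquad\partial:=(\nabla_{x'},\partial_c).
$$
The function $\Psi$ is strictly convex. Taking $(x',c)$ as coordinates, we have
$$
D(W_1^\tau)=\iint_{\Phi(2R)<c<\Phi(R)}\big[\Psi(\partial l+e^{-\tau}\partial q)+\Psi(\partial l-e^{-\tau}\partial q)\big]\,dx'\,dc.
$$
The integrand is convex in $e^{-\tau}$. Hence $D(W_1^\tau)-D(W_1)\le-(1-e^{-\tau})X_j$, where
$$
X_j:=\iint_{\Phi(2R)<c<\Phi(R)}\big[\Psi(\partial l+\partial q)+\Psi(\partial l-\partial q)-2\Psi(\partial l)\big]\,dx'\,dc.
$$
The integrand is nonnegative, and $X_j$ does not depend on $R'$.

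Combine this with \eqref{lower}, divide by $\tau$, and let $\tau\to0$, $j\to\infty$ and $R'\to\infty$ in this order. We find $X_j\to0$. The functions $l$ and $q$ converge in $C^1_{\rm loc}$ to the corresponding functions for $S$. By Fatou's lemma and strict convexity, the limit of $q$ is constant. Thus the surfaces $\{S=c,\ |x|>R/2\}$, $\Phi(2R)<c<\Phi(R)$, have a common plane of symmetry orthogonal to the $x_1$-axis. The direction was arbitrary, so these surfaces are concentric spheres.
$\Box$\vspace{5pt}

\noindent
{\bf Proof of Proposition~\ref{Pcore}.}
It suffices to prove the convergence along a subsequence of an arbitrary subsequence. So we may assume that $u_n\to u_\infty$ in $L^p_{\rm loc}$, and in $C^{2,1}_{\rm loc}$ for large $|x|$.
\vspace{3pt}\newline
\underline{Step 1}: Assume $A\le0$. Let $\ve>0$ and let $R$ be large. By \eqref{Phi} and \eqref{hyp}, on any bounded time interval we have $u_n>\Phi_\ve$ on $\partial B_R$ for large $n$. The function $(\Phi_\ve-u_n)_+\le\ve^{-m}$ is a subsolution of $\partial_tv+Hv=0$. Hence \eqref{decay} gives $u_\infty\ge\Phi_\ve$, and letting $\ve\to0$ we get $u_\infty\ge U_*$. Set
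$$
y(x):=\int_\R\frac{u_\infty(x,t)-U_*(x)}{\cosh t}\,dt\ge0.
$$
By \eqref{morrey} and the convexity of $u^p$,
\begin{equation}
\label{y}
\int_{B_r}y\,dx\le Cr^{N-m}\quad(r\le1),\qquad-\Delta y\ge(\Lambda|x|^{-2}-1)y\quad\mbox{in distributions}.
\end{equation}
Fix $s\in(m,\gamma)$ and $r_1>0$ such that $\Lambda|x|^{-2}-1\ge g(s)|x|^{-2}$ in $B_{r_1}$. Let $\phi:=|x|^{2s+2-N}$ and $\psi:=|x|^{-s}G(\phi)$. Here $G\ge0$ is smooth, convex, linear and nonconstant near infinity, and such that ${\rm supp}\,\psi\subset B_{r_1}$. Then
$$
\Delta\psi+g(s)|x|^{-2}\psi=|x|^{-s}G''(\phi)|\nabla\phi|^2\ge0.
$$
Test \eqref{y} with $\psi$, cut off at $|x|=\lambda$. The cutoff error is $O(\lambda^{s-m})$, so $\int y\,|x|^{-s}G''(\phi)|\nabla\phi|^2dx\le0$. Thus $y$ vanishes in an annulus. Since $-\Delta y+y\ge0$, we get $y\equiv0$. Therefore $u_\infty=U_*$ and $A=0$, and Lemma~\ref{Lstrong} gives the assertion.
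\vspace{3pt}\newline
\underline{Step 2}: From now on let $A>0$. After rescaling we may take $A=b$. Set $z:=u_\infty-\Phi$. Then $z=o(h)$ as $|x|\to\infty$, uniformly in $t$, and $u_\infty\le U_*$ for $|x|\ge R_1$ with $R_1$ large. For a suitable $C$ and any $\delta>0$, the function $(|z|-C|x|^{-\gamma_*}-\delta h)_+$ is a bounded subsolution of $\partial_tv+Hv=0$ in $\{|x|>R_1\}\times\R$. It vanishes for $|x|=R_1$ and outside a fixed ball, so it is zero by \eqref{decay}. Let $\delta\to0$ and use interior estimates. After enlarging $R_1$, we see that $u_\infty(\cdot,t)$ satisfies \eqref{Sdecay} uniformly in $t$.

Let $\chi$ be a standard cutoff function, equal to $1$ in $B_R$ and supported in $B_{2R}$. Set
$$
{\mathcal E}_n(t):=\int\chi^2\Big[\frac12|\nabla(u_n-\Phi)|^2-\frac{u_n^{p+1}}{p+1}+\Phi^pu_n\Big]dx.
$$
Then
$$
{\mathcal E}_n'\le-\frac12\int\chi^2|\partial_tu_n|^2dx+2\int|\nabla\chi|^2|\nabla(u_n-\Phi)|^2dx.
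$$
In the limit $n\to\infty$ the last term is at most $CR^{N-4-2\gamma_*}=CR^{-d}$. By \eqref{morrey}, the integral of $|{\mathcal E}_n|$ over any fixed unit interval is at most $C_R$ for large $n$. Integrating against a cutoff function of $t$, we obtain, for $T\ge1$,
$$
\limsup_{n\to\infty}\frac1T\int_{-2T}^{-T}\int_{B_R}|\partial_tu_n|^2\,dx\,dt\le\frac{C_R}{T}+CR^{-d}.
$$
Take $R=j$ and $T=T_j\ge j$ so large that the right-hand side tends to $0$ as $j\to\infty$. Then choose $n_j$ large and $s_j\in[-2T_j,-T_j]$ so that $v_j(x,t):=u_{n_j}(x,t+s_j)$ is an inner sequence and
\begin{equation}
\label{vj}
\int_{-1}^1\int_{B_j}|\partial_tv_j|^2\,dx\,dt\to0,\qquad|u_{n_j}-u_\infty|\le\frac1j\quad\mbox{in}\quad\{R_1\le|x|\le j\}\times[-3T_j,T_j].
\end{equation}
Along a subsequence, $v_j$ converges in $L^p_{\rm loc}(\R^N\times(-1,1))$ to a time-independent distributional solution $S\in H^1_{\rm loc}\cap L^{p+1}_{\rm loc}$. The convergence holds in $C^{2,1}_{\rm loc}$ for $|x|>R_1$, and $S$ satisfies \eqref{Sdecay}.
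\vspace{3pt}\newline
\underline{Step 3}: We prove that $S=\Phi$. By \eqref{morrey}, \eqref{vj} and a diagonal argument, there are times $\tau_j\in(-1/2,1/2)$ such that $w_j:=v_j(\cdot,\tau_j)$ satisfies the first condition in \eqref{gj}. The second one follows from \eqref{vj} and the minimum principle, because $v_j$ is a positive supersolution of the heat equation and $T_j\to\infty$. By Lemma~\ref{Lsym}, $S$ is radial about a point $x_0$ in some annulus.

Let $\Sigma$ be the compact set of points near which $S$ is not essentially bounded. Let $x\in\Sigma$ and let $r$ be small. Applying Lemma~\ref{Leps} on about $r^{-2}$ disjoint time intervals, we get
$$
\liminf_{j\to\infty}\int_{-1}^1\int_{B(x,r)}v_j^{p+1}\,dy\,dt\ge cr^{N-2m-2}.
$$
So there are at most $Cr^{-(N-2m-2)}$ disjoint balls of radius $r$ centered on $\Sigma$. Hence ${\mathcal H}^{N-1}(\Sigma)=0$, and $\R^N\setminus\Sigma$ is connected. In this set $S$ is positive and real analytic, so its angular derivatives about $x_0$ vanish there. Since $S\in H^1_{\rm loc}$, it is radial about $x_0$ and $\Sigma\subset\{x_0\}$. Thus $S(x_0+\cdot)$ is $U_*$ or some $\Phi_\ve$. Now \eqref{Phi}, \eqref{Sdecay} and $m+1<\gamma<\gamma_*$ force $x_0=0$ and $S=\Phi$.
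\vspace{3pt}\newline
\underline{Step 4}: Let $\chi$ be as in Step~2, with $R>R_1$, and let $Zv:=x\cdot\nabla v+\frac{N-2}{2}v$. Multiplying the equation by $\chi Zv_j$ gives the Pohozaev identity
$$
\Big(\frac{N-2}{2}-\frac{N}{p+1}\Big)\int\chi v_j^{p+1}\,dx=\int\chi\,\partial_tv_j\,Zv_j\,dx+{\mathcal B}(v_j).
$$
Here ${\mathcal B}(v_j)$ depends only on $v_j$ and $\nabla v_j$ on ${\rm supp}\,\nabla\chi$, and the constant on the left is positive. The same identity holds for $\Phi$. By \eqref{morrey} and \eqref{vj}, we get $\iint\chi v_j^{p+1}\to\iint\chi\Phi^{p+1}$, where the time integral is over $(-1/2,1/2)$. Thus $v_j\to\Phi$ in $L^{p+1}_{\rm loc}$ there. By Lemma~\ref{Leps}, $u_{n_j}(\cdot,s_j)\to\Phi$ locally uniformly in $\R^N$.

Let $\delta\in(0,1)$ and let $R$ be large. By \eqref{Phi}, \eqref{vj} and $z=o(h)$, for large $j$ we have $\Phi_{1+\delta}\le u_{n_j}\le\Phi_{1-\delta}$ on the parabolic boundary of $B_R\times[s_j,T_j]$. The comparison principle gives the same inequalities inside. Since $s_j\to-\infty$ and $T_j\to\infty$, the proposition follows.
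$\Box$

\section{Expansion around approximate singular solutions}
Conditions (N) and (S) are assumed throughout this section.
\begin{definition}
Let $M>\kappa$. A pair $(U,\xi)$ is an approximate solution of order $M$ if $\xi$ is an $\R^N$-valued polynomial with $\xi(0)=0$, the function $U$ is smooth in some $Q_{\rho_0}$, and for some $\delta_0\in(0,1]$
$$
|U-U_*|\le C|x|^{\delta_0}U_*,\qquad|\partial_tU-\Delta U-\xi'\cdot\nabla U-U^p|\le C|x|^{-m-2}\sigma^M\quad\mbox{in}\quad Q_{\rho_0}.
$$
\end{definition}
For example, $(U_*,0)$ is an approximate solution of every order. We take $\rho_0$ so small that $|U-U_*|\le U_*/4$ in $Q_{\rho_0}$. With $\vartheta:=L/4$, set
$$
\zeta(x,t):=\frac{u(x+\xi(t),t)-U(x,t)}{h(x)},\qquad
\eta(\rho):=\sup_{Q_\rho}\min\{|\zeta|,\vartheta|x|^\kappa\}\quad(0<\rho\le\rho_0).
$$
Thus $|\zeta|\le\eta(\rho)$ at all points of $Q_\rho$ with $\vartheta|x|^\kappa>\eta(\rho)$. Where $|\zeta|\le\vartheta|x|^\kappa$, we have $h|\zeta|\le U_*/4$, and Taylor's formula gives
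\begin{equation}
\label{eqz}
\partial_t\zeta-\cL\zeta-\xi'\cdot\nabla\zeta=F,\qquad
|F|\le C|x|^{-2}\big[(|x|^{\delta_0}+|x|^{-\kappa}|\zeta|)|\zeta|+|x|^\kappa\sigma^M\big].
\end{equation}
The goal of this section is the following dichotomy.
\begin{proposition}
\label{Pexp}
Let $(U,\xi)$ be an approximate solution of order $M$. Then one of the following holds as $\rho\to0$.
\begin{itemize}
\item[{\rm (i)}] $\eta(\rho)=O(\rho^\nu)$ for every $\nu<M$.
\item[{\rm (ii)}] There exist $\mu\in\cD\cap(\kappa,M)$ and $P\in\cP_\mu\setminus\{0\}$ such that $\eta(\rho)=O(\rho^\mu)$ and $\rho^{-\mu}\zeta(\rho x,\rho^2t)\to P(x,t)$ locally uniformly in $\R^N_*\times(-\infty,0)$.
\end{itemize}
\end{proposition}
We first prove two lemmas.
\begin{lemma}
\label{Lblow}
Let $0<\mu_1\le\mu_2$, $\rho_n\to0$ and $\rho_n^M\le\eta_n=o(\rho_n^\kappa)$. Assume that
\begin{equation}
\label{growth}
\eta(K\rho_n)\le C(K^{\mu_1}+K^{\mu_2})\eta_n\quad\mbox{for}\quad0<K\le\rho_0/\rho_n.
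\end{equation}
Then the following hold along a subsequence.
\begin{itemize}
\item[{\rm (a)}] $\zeta_n(x,t):=\eta_n^{-1}\zeta(\rho_nx,\rho_n^2t)$ converges to some $P\in\sum_{\mu_1\le\mu\le\mu_2}\cP_\mu$, uniformly on $Q_K\cap\{|x|\ge1/K\}$ for every $K$.
\item[{\rm (b)}] Let $s_n\to s\in[-1,0)$. The inner sequence with $r_n=\eta_n^{1/\kappa}$, $t_n=\rho_n^2s_n$ and $x_n=\xi(t_n)$ satisfies \eqref{hyp} with $A=-P(0,s)$.
\item[{\rm (c)}] If $P=0$, then $\eta(\rho_n)=o(\eta_n)$.
\end{itemize}
\end{lemma}
{\bf Proof.}
Set $e_n:=\eta_n^{1/\kappa}/\rho_n\to0$, and fix $0<\delta<\min\{\delta_0,d-2\}$. By \eqref{growth} and \eqref{eqz}, in $Q_K\cap\{|x|\ge C_Ke_n\}$ we have $|\zeta_n|\le C(K^{\mu_1}+K^{\mu_2})$ and
$$
|{\mathcal M}_n\zeta_n|\le C_K|x|^{-2}\big[(e_n/|x|)^\delta+\rho_n^\delta|x|^\delta\big],\qquad
{\mathcal M}_n:=\partial_t-\cL-\rho_n\xi'(\rho_n^2t)\cdot\nabla.
$$
Interior estimates and Lemma~\ref{Llin} give (a).

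We claim that, for every $\epsilon>0$, there exists $r\in(0,1)$ such that, for large $n$,
\begin{equation}
\label{tube}
|\zeta_n(x,t_0)-P(0,t_0)|\le\epsilon+C(e_n/|x|)^\delta\quad\mbox{for}\quad C_2e_n\le|x|\le r,\ -2\le t_0<0.
\end{equation}
Here $C_2$ is the constant $C_K$ for $K=2$, and $C$ is independent of $\epsilon$. For large $n$ and $|x|\le r$,
$$
{\mathcal M}_n|x|^{-\delta}\ge c|x|^{-\delta-2},\qquad{\mathcal M}_n(1-|x|^\delta)\ge c|x|^{\delta-2},\qquad
{\mathcal M}_n\beta\ge0,
$$
where $\beta:=e^{-(t-t_0+r)/r^2}(2-|x|^2/r^2)$. By (a) and the continuity of $P$, if $r$ is small and $n$ is large, then $|\zeta_n-P(0,t_0)|\le\epsilon/2$ for $|x|=r$ and $t_0-r\le t\le t_0$. The maximum principle in $\{C_2e_n\le|x|\le r\}\times[t_0-r,t_0]$ yields
$$
|\zeta_n-P(0,t_0)|\le\frac\epsilon2+C(e_n/|x|)^\delta+C\rho_n^\delta(1-|x|^\delta)+C\beta.
$$
Since $\beta\le2e^{-1/r}$ at $t=t_0$, this proves \eqref{tube}.

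For the sequence in (b), put $\tilde x:=x+(\xi(t_n)-\xi(t_n+r_n^2t))/r_n=x+O(r_n)$. On compact subsets of $\R^N_*\times\R$ we have
$$
u_n(x,t)=U_*(\tilde x)(1+O(r_n^{\delta_0}))+h(\tilde x)\,\zeta_n(e_n\tilde x,s_n+e_n^2t).
$$
So \eqref{tube} gives \eqref{hyp} with $\omega(R)=CR^{-\delta}$.

Suppose that $P=0$ and (c) fails. Then, along a subsequence, there are $(y_n,s_n)\in Q_1$ with $|\zeta_n(y_n,s_n)|\ge c$ and $|y_n|\ge ce_n$. By (a) and \eqref{tube}, $|y_n|/e_n$ is bounded. By \eqref{growth} with $K=\sigma(y_n,s_n)$, the numbers $\sigma(y_n,s_n)$ stay away from $0$. We may therefore assume $s_n\to s<0$. Now (b) and Proposition~\ref{Pcore} with $A=0$ give $\zeta_n(y_n,s_n)\to0$, a contradiction.
$\Box$
\begin{lemma}
\label{Luniq}
As $\rho\to0$, $u_\rho\to U_*$ in $L^{p+1}_{\rm loc}$ and uniformly on $Q_K\cap\{|x|\ge1/K\}$ for every $K$. Furthermore, $\eta(\rho)=o(\rho^\kappa)$ for every approximate solution.
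\end{lemma}
{\bf Proof.}
Consider first the pair $(U_*,0)$, and set $\beta(\rho):=\rho^{-\kappa}\eta(\rho)\le\vartheta$. By Lemma~\ref{Lstrong} and \eqref{morrey}, for any sequence $\rho_n\to0$,
\begin{equation}
\label{equiv}
u_{\rho_n}\to U_*\ \mbox{in}\ L^1_{\rm loc}\quad\Longleftrightarrow\quad\beta(K\rho_n)\to0\ \mbox{for every}\ K>0.
\end{equation}
Choose $\epsilon\in(0,1)$ with $[\kappa-\epsilon,\kappa+\epsilon]\cap\cD=\emptyset$, and set
$$
\Theta(\rho):=\sup_{0<r\le\rho_0}\beta(r)\min\{r/\rho,\rho/r\}^\epsilon.
$$
This function is continuous, $\Theta\ge\beta$, and $\liminf_{\rho\to0}\Theta(\rho)=0$ by (S) and \eqref{equiv}.

Suppose that $\limsup_{\rho\to0}\beta(\rho)>0$. Then, for each large $n$, there are arbitrarily small $\rho_n'$ with $\Theta(\rho_n')=1/n$. Let $r=\rho_n$ attain at least half of the supremum defining $\Theta(\rho_n')$. Then $\beta(\rho_n)\ge1/(2n)$, $|\log(\rho_n/\rho_n')|\le C\log n$, and
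$$
\beta(K\rho_n)\le2\max\{K,1/K\}^\epsilon\beta(\rho_n).
$$
By \eqref{GK} with center $(0,0)$, $\int_0^1\int|\tau\partial_\tau w|^2\Gamma\,dy\,d\tau/\tau<\infty$. So we can take $\rho_n'$ so small that $\rho_n\le1/(2n)$ and $u_{\rho_n}-u_{\rho_n'}\to0$ in $L^2_{\rm loc}$. Since $\Theta(\rho_n')\to0$, two applications of \eqref{equiv} give $\beta(\rho_n)\to0$. Now Lemma~\ref{Lblow} applies with $\eta_n=\eta(\rho_n)$, $\mu_1=\kappa-\epsilon$, $\mu_2=\kappa+\epsilon$ and $M=\kappa+1$. The limit $P$ is zero by the choice of $\epsilon$, and this contradicts Lemma~\ref{Lblow}~(c).

Thus $\beta(\rho)\to0$, and the first assertion follows from \eqref{equiv} and Lemma~\ref{Lstrong}. It implies the second, because $|\xi(t)|\le C|t|$ and $U/U_*\to1$ as $x\to0$.
$\Box$\vspace{5pt}

\noindent
{\bf Proof of Proposition~\ref{Pexp}.}
\newline
\underline{Step 1}: Let $\kappa\le\mu_1<\mu_2\le M$, and suppose that $\eta(\rho)$ is $O(\rho^{\mu_1})$ but not $O(\rho^{\mu_2})$. The supremum of $\eta(\rho)/(\rho^{\mu_2}+\rho^{\mu_1}/n)$ over $(0,\rho_0]$ is finite and tends to $\infty$ with $n$. Let $\rho_n$ attain at least half of it, and set $\eta_n:=\eta(\rho_n)$. Then \eqref{growth} holds, $\eta_n\rho_n^{-\mu_2}\to\infty$ and $\rho_n\to0$. By Lemmas~\ref{Lblow} and \ref{Luniq}, along a subsequence,
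\begin{equation}
\label{star}
\eta_n\rho_n^{-\mu_2}\to\infty,\qquad\zeta_n\to\tilde P\in\sum_{\mu_1\le\mu'\le\mu_2}\cP_{\mu'},\qquad\tilde P\ne0.
\end{equation}
In particular $[\mu_1,\mu_2]$ meets $\cD$.

Let $\mu:=\sup\{\nu:\eta(\rho)=O(\rho^\nu)\}\ge\kappa$, and assume that (i) fails, so that $\mu<M$. Since $\cD$ is locally finite and $\kappa\notin\cD$, the preceding observation shows that $\mu\in\cD$ and $\mu>\kappa$.
\vspace{3pt}\newline
\underline{Step 2}: We show that the components of degree $\mu$ converge. Fix $\nu_0\in(\kappa,\mu)$ and set $\alpha:=(\nu_0-\kappa)/(2\kappa)$ and $\lambda(t):=|t|^{(1+\alpha)/2}$. Let $\chi(x,t)$ be the product of two standard cutoff functions. The first vanishes for $|x|\le\lambda(t)$ and equals $1$ for $|x|\ge2\lambda(t)$. The second equals $1$ near $x=0$ and is supported in a small fixed ball. For small $|t|$, on ${\rm supp}\,\chi$ we have $|x|\ge\sigma^{1+\alpha}$, and hence
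$$
|x|^{-\kappa}\eta(\sigma)\le C\sigma^{(\nu_0-\kappa)/2}<\vartheta.
$$
So $|\zeta|\le\eta(\sigma)$ and \eqref{eqz} hold there. Set $\epsilon:=\min\{\delta_0,(\nu_0-\kappa)/2,\alpha(d-2)\}$. Choose $\nu\in[\nu_0,\mu)$ with $\nu>\mu-\epsilon/2$. Then $|\zeta|\le C\sigma^\nu$ and $|F|\le C|x|^{-2}\sigma^{\nu+\epsilon}$ on ${\rm supp}\,\chi$.

For $P_1\in\cP_\mu$ set $c_{P_1}(t):=\int\chi\zeta P_1^*h^2\,dx$. Then
$$
c_{P_1}'(t)=\int\big[\chi FP_1^*+\zeta(\partial_t+\cL)(\chi P_1^*)\big]h^2\,dx-\int\zeta\,\xi'\cdot\nabla(\chi P_1^*h^2)\,dx.
$$
Write $\rho=\sqrt{|t|}$ and use \eqref{adj} and $d>2$. The term with $F$ is $O(\rho^{\nu+\epsilon-\mu-2})$. The inner cutoff contributes $O(\rho^{\nu-\mu-d}\lambda^{d-2})=O(\rho^{\nu+\alpha(d-2)-\mu-2})$, and the outer cutoff contributes an exponentially small amount. The last integral is $O(\rho^{\nu-\mu-1})$. Therefore $|c_{P_1}'(t)|\le C|t|^{\epsilon/4-1}$, and there is a unique $P\in\cP_\mu$ such that
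\begin{equation}
\label{coef}
c_{P_1}(-\rho^2)=\langle P,P_1\rangle+O(\rho^{\epsilon/2})\quad\mbox{for all}\quad P_1\in\cP_\mu.
\end{equation}
\underline{Step 3}: Whenever $\zeta_n\to\tilde P$ as in Lemma~\ref{Lblow}, dominated convergence gives
\begin{equation}
\label{proj}
\eta_n^{-1}\rho_n^\mu\,c_{P_1}(-\rho_n^2)\to\langle\tilde P,P_1\rangle.
\end{equation}
Suppose that $\eta(\rho)$ is not $O(\rho^\mu)$. Apply \eqref{star} with $\mu_2=\mu$ and $\mu_1$ close to $\mu$. We get $\tilde P\in\cP_\mu\setminus\{0\}$, while \eqref{coef} and \eqref{proj} give $\tilde P=0$. Hence $\eta(\rho)=O(\rho^\mu)$. If $P=0$, then \eqref{star} with $\mu_1=\mu$ and $\mu_2\in(\mu,\mu+\epsilon/2)$ close to $\mu$ gives the same contradiction. Hence $P\ne0$. Finally, for any $\rho_n\to0$, apply Lemma~\ref{Lblow} with $\eta_n=\rho_n^\mu$ and $\mu_1=\mu_2=\mu$. By \eqref{coef} and \eqref{proj}, every subsequential limit equals $P$. Thus (ii) holds.
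$\Box$

\section{Proof of Theorem~\ref{T}}
We first construct approximate solutions. Let $\Xi\subset(0,\infty)$ be the additive semigroup generated by $1$ and the numbers $m-\gamma_k$ with $k\ge2$. These numbers are positive by \eqref{roots} and tend to $\infty$, so $\Xi$ is locally finite. Write $r=|x|$. Let $\cA$ be the algebra of finite sums of monomials
$$
t^jr^s(\log r)^iY_k(x/r),\qquad s\in\Xi,\quad i,j,k\in\{0,1,2,\dots\}.
$$
Such a monomial has degree $s+2j\in\Xi$. Let $\cA_e$ be the span of those of degree $e$.

The operator ${\mathcal T}f:=r^2U_*^{-1}(\partial_t+H)(U_*f)$ maps $\cA_e$ onto itself. Indeed, for fixed $j$, $s$ and $Y_k$, the part coming from $H$ acts on the polynomials in $\log r$ as a nonzero differential operator with constant coefficients, and such an operator is onto. The part $r^2\partial_t$ lowers $j$, so we conclude by induction on $j$.

Let $f\in\cA$, let $\xi$ be a polynomial with $\xi(0)=0$, and set $U:=U_*(1+f)$. Then
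\begin{equation}
\label{res}
\begin{split}
&r^2U_*^{-1}(\partial_tU-\Delta U-\xi'\cdot\nabla U-U^p)\\
&\qquad={\mathcal T}f-r^2U_*^{-1}\xi'\cdot\nabla(U_*(1+f))-L^{p-1}[(1+f)^p-1-pf].
\end{split}
\end{equation}
Expanding $(1+f)^p$, we obtain a formal series with one term in each $\cA_e$. We call $(f,\xi)$ a \emph{formal solution of order $M$} if the terms of degree at most $M$ vanish. Near the origin we have $|f|\le Cr^{\delta_0}$ for some $\delta_0>0$, and each monomial of degree greater than $M$ is $O(\sigma^M)$. By Taylor's formula, $(U,\xi)$ is then an approximate solution of order $M$.
\begin{lemma}
\label{Labs}
Let $(f,\xi)$ be a formal solution of order $M$ for which Proposition~{\rm\ref{Pexp}~(ii)} holds with $P(0,-1)=0$. Then there is a formal solution $(\tilde f,\tilde\xi)$ of order $M$ whose error $\tilde\zeta$ satisfies $\rho^{-\mu}\tilde\zeta(\rho x,\rho^2t)\to0$ pointwise in $\R^N_*\times(-\infty,0)$ as $\rho\to0$.
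\end{lemma}
{\bf Proof.}
Set $e:=\mu-\kappa\in(0,M)$. Since $P(0,-1)=0$, the function $P$ is a sum of terms \eqref{poly} with $k\ge1$. By \eqref{roots}, every monomial of $hP/U_*$ lies in $\cA_e$, except possibly the one with $k=1$ and $i=0$. Hence
$$
hP=U_*f_e-t^jv\cdot\nabla U_*,\qquad f_e\in\cA_e,\quad v\in\R^N,
$$
where either $v=0$, or $2j-1=e$ and thus $j\ge1$.

Add $f_e$ to $f$ and $t^jv$ to $\xi$. In \eqref{res} this does not affect the terms of degree less than $e$. Since $H\nabla U_*=0$, the term of degree $e$ changes by $r^2U_*^{-1}(\partial_t+H)(hP)=0$. Using the surjectivity of ${\mathcal T}$, we then add terms of degrees in $(e,M]$ to $f$, in increasing order, to cancel all the remaining terms of degree at most $M$. This defines $(\tilde f,\tilde\xi)$ and $\tilde U:=U_*(1+\tilde f)$. We have
$$
(h\tilde\zeta)(x,t)=(h\zeta)(x+t^jv,t)+[U(x+t^jv,t)-U(x,t)]-(\tilde U-U)(x,t).
$$
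Evaluate at $(\rho x,\rho^2t)$, multiply by $\rho^{\gamma-\mu}=\rho^{m-e}$, and let $\rho\to0$. The right-hand side tends to $hP+t^jv\cdot\nabla U_*-U_*f_e=0$.
$\Box$\vspace{5pt}

\noindent
{\bf Proof of Theorem~\ref{T}.}
Lemma~\ref{Luniq} gives the convergence of $u_\rho$. It also shows that $u(x,t)/U_*(x)\to1$ as $x\to0$ with $|x|\ge\sqrt{|t|}$. This proves the assertions on the blow-up point and on $u(\cdot,T)$.

Fix $M>\kappa$ and start from $(f,\xi)=(0,0)$. Apply Proposition~\ref{Pexp}. If (ii) holds with $P(0,-1)=0$, replace the pair by the one in Lemma~\ref{Labs} and repeat. If (ii) holds for the new pair, then its degree $\mu$ is strictly larger than the previous one. Since $\cD\cap(\kappa,M)$ is finite, the process stops at a pair for which either (i) holds, or (ii) holds with $P(0,-1)\ne0$.

Assume that the second case occurs for some $M$. Then $P$ contains a term \eqref{poly} with $k=0$, so $\mu=2\ell$ for an integer $\ell>\kappa/2$. Let $t_n\to-0$. Apply Lemma~\ref{Lblow}~(b) with $\rho_n=\sqrt{|t_n|}$, $\eta_n=|t_n|^\ell$ and $s_n=-1$, and then Proposition~\ref{Pcore}. We get $-P(0,-1)=bc^\kappa$ for some $c>0$, which does not depend on the sequence. With $\ve(t):=c|t|^{\ell/\kappa}$, we also get, for every $K$,
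$$
\sup_{|x|\le K\ve(t)}\Big|\frac{u(x+\xi(t),t)}{\Phi_{\ve(t)}(x)}-1\Big|\to0\quad\mbox{as}\quad t\to-0.
$$
Now let $K$ be large, let $|x|\ge K\ve(t)$, and let $\sigma$ be small. Then
$$
|x|^{-\kappa}\eta(\sigma)\le C|x|^{-\kappa}\sigma^{2\ell}\le C(K^{-\kappa}+|x|^{2\ell-\kappa})<\vartheta,
$$
so that $|\zeta|\le\eta(\sigma)$. Together with \eqref{Phi}, this yields
$$
\Big|\frac{u(x+\xi(t),t)}{U_*(x)}-1\Big|+\Big|\frac{\Phi_{\ve(t)}(x)}{U_*(x)}-1\Big|\le C(K^{-\kappa}+|x|^{2\ell-\kappa}+|x|^{\delta_0}).
$$
Since $K$ is arbitrarily large, (a) follows.

Otherwise, for every $\nu>\kappa$ there is an approximate solution with $\eta(\rho)=O(\rho^\nu)$. Take $C$ large and $|x|=C|t|^{\nu/(2\kappa)}$. For small $|t|$ we have $\sigma=\sqrt{|t|}$ and $\vartheta|x|^\kappa>\eta(\sigma)$. Hence
$$
u(x+\xi(t),t)\ge\frac12U_*(x)\ge c|t|^{-m\nu/(2\kappa)}.
$$
As $\nu$ is arbitrary, (b) follows. Assertions (a) and (b) exclude each other, and the proof is complete.
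$\Box$\vspace{5pt}

\noindent
{\bf Proof of Corollary~\ref{Co}.}
The hypothesis excludes (b), so (a) holds. Since $a$ is an isolated blow-up point, $\ve(t)^m\|u(t)\|_{L^\infty(B(a,r))}\to1$ for small $r$. If $x(t)$ is a maximum point, then $x(t)\to a$ and $\Phi((x(t)-\xi(t))/\ve(t))\to1$. As $\Phi$ is strictly decreasing in $|x|$, we conclude that $|x(t)-\xi(t)|=o(\ve(t))$.
$\Box$

\end{document}
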